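# The modulus of a composition operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the spectral type and multiplicity of $C_\varphi^*C_\varphi$ on the Hardy space $H^2$ for every nonconstant holomorphic selfmap $\varphi$ of the unit disc. Let $c(\alpha)$ be the mass of the singular part of the Aleksandrov–Clark measure of $\varphi$ at $\alpha$. The essential spectrum is the interval $[\inf c,\max c]$. Below $\max c$ the spectrum is purely absolutely continuous, and its multiplicity at almost every $\lambda$ in this interval is the number of connected components of $\{c\ge\lambda\}$. Above $\max c$ it consists of simple eigenvalues, and the $n$th eigenfunction has exactly $n-1$ zeros. We apply this to norms and to rationally induced operators.

## Introduction

Each holomorphic selfmap $\varphi$ of the open unit disc $\mathbb U$ induces a bounded operator $C_\varphi f=f\circ\varphi$ on the Hardy space $H^2$. This paper concerns the square of its modulus,
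$$A=C_\varphi^*C_\varphi .$$
The spectral decomposition of $A$ is the singular value decomposition of $C_\varphi$, and the top of its spectrum is $\|C_\varphi\|^2$. We aim to describe this decomposition with no regularity assumption on $\varphi$.

Access to $A$ has been a principal reason for seeking adjoint formulas. Cowen's formula [5] for linear-fractional symbols led to computations of norms [10], of singular value decompositions [4], and of essential spectra [14]. Following work of Cowen and Gallardo [6], Hammond, Moorhouse, and Robbins [11] found the adjoint for rational symbols. Bourdon and Shapiro [1] then showed that this formula comes from a partial fraction expansion of a composed reproducing kernel.

For general symbols the essential norm is known [3, 19], the singular values of compact $C_\varphi$ have been studied in depth [15, 16], and there are recent descriptions of the spectrum of $C_\varphi$ itself [8]. As far as we know, however, neither the spectral type nor the multiplicity of $A$ has been determined for noncompact $C_\varphi$, even in the class of rational symbols.

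Two examples show what can happen. If $\varphi(z)=rz$ with $0<r<1$, then
$$Az^n=r^{2n}z^n ,$$
so the eigenvalues are simple and each eigenfunction has one more zero than its predecessor. If $\varphi$ is inner and $\varphi(0)\ne0$, then $A$ is a Toeplitz operator with a Poisson kernel as symbol. It has no eigenvalues, and its spectrum is an absolutely continuous interval.

We prove that every composition operator is a combination of these two patterns, with the essential norm as the dividing line. The continuous part is determined, up to unitary equivalence, by one function on the circle. The result is the counterpart for composition operators of the theorem of Rosenblum and Ismagilov on self-adjoint Toeplitz operators [13, 18]; see also [20].

After collecting background in §1, we state the theorem in §2 and derive the adjoint formula on which it rests. The analysis at a single boundary point occupies §3, and §4 completes the proof. In §5 we turn to norms and rational symbols.

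## 1. Background material

Throughout, $\varphi$ is nonconstant, $a=\varphi(0)$, and $m$ is normalized arclength on $\partial\mathbb U$. We write
$$K_b(z)=\frac1{1-\bar bz},\qquad k_b=\frac{K_b}{\|K_b\|},\qquad P_z(\alpha)=\frac{1-|z|^2}{|\alpha-z|^2}.$$
The forward shift is $S$, the Toeplitz operator with symbol $h$ is $T_h$, and $u\otimes v$ is the operator $f\mapsto\langle f,v\rangle u$. For a measure $\sigma$ on $\mathbb U$, the operator with form $\int f\bar g\,d\sigma$ is $T_\sigma$. Since $T_\sigma=\int K_z\otimes K_z\,d\sigma$, its trace norm is at most $\int(1-|z|^2)^{-1}d|\sigma|$.

**1.1. The contact function.** Let $\mu$ be the distribution of the boundary values of $\varphi$, and let $\nu$ be its restriction to $\mathbb U$. The measure $\nu$ has no atoms, and it vanishes exactly when $\varphi$ is inner.

For $|\alpha|=1$, the Aleksandrov–Clark measure of $\varphi$ at $\alpha$ is the measure whose Poisson integral is $P_{\varphi(z)}(\alpha)$. Its total mass is $P_a(\alpha)$, and its absolutely continuous part has mass $\int P_z(\alpha)\,d\nu(z)$. Its singular part therefore has mass
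$$c(\alpha)=P_a(\alpha)-\int_{\mathbb U}P_z(\alpha)\,d\nu(z)\ \ge 0. \tag{1}$$
We call $c$ the *contact function*, and denote its infimum and supremum by $c_{\inf}$ and $c_{\sup}$.

We have $\int h\,d\mu=h(a)$ whenever $h$ is harmonic on $\mathbb U$ and continuous on its closure. Hence the restriction of $\mu$ to the circle is $c\,dm$, and
$$\langle Af,g\rangle=\int f\bar g\,d\mu,\qquad A=T_c+T_\nu . \tag{2}$$

**1.2. Between two Toeplitz operators.**

**Proposition 1.** *There are continuous functions $c_n$ decreasing to $c$ at every point of $\partial\mathbb U$, and trace class operators $R_n$, such that*
$$T_c\le A\le T_{c_n}+R_n .$$
*Thus $c$ is upper semicontinuous, $A\ge c_{\inf}$, and the essential spectrum of $A$ lies in $[c_{\inf},c_{\sup}]$.*

*Proof.* Put
$$c_n=c+\int|z|^{2n}P_z\,d\nu=P_a-\int(1-|z|^{2n})P_z\,d\nu .$$
The last integrand is at most $4n$, so $c_n$ is continuous. Since $|f|^2$ is dominated in $\mathbb U$ by its Poisson integral, $S^{*n}AS^n\le T_{c_n}$. The difference $R_n=A-S^{*n}AS^n=T_{(1-|z|^{2n})\nu}$ is trace class. Finally, $\max c_n\to c_{\sup}$ by compactness. $\square$

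If $\theta$ is a Blaschke factor and $p$ is a polynomial, then
$$\langle p(A)\theta^nf,\theta^ng\rangle\to\int p(c)f\bar g\,dm\qquad(f,g\in H^2). \tag{3}$$
Indeed, $T_\nu\theta^nf\to0$ by dominated convergence. So if $A$ is extended by zero to $L^2$, then $\bar\theta^nA\theta^n$ converges strongly to multiplication by $c$.

**1.3. Fibres and diagonals.** Let $E(\cdot)$ be the spectral measure of $A$. Represent $A$ as multiplication by $\lambda$ on a direct integral $\int^\oplus\mathcal H_\lambda\,d\rho(\lambda)$ over $[0,\|A\|]$. We take $\rho=d\lambda+\rho_s$ with $\rho_s$ singular, and we allow $\mathcal H_\lambda=\{0\}$.

A trace class operator $T=\sum u_j\otimes v_j$ has a *diagonal* $T(\lambda)=\sum u_j(\lambda)\otimes v_j(\lambda)$. It is characterized by
$$\operatorname{tr}(TD)=\int\operatorname{tr}\big(T(\lambda)D(\lambda)\big)\,d\rho$$
for decomposable $D$, and it satisfies $\int\|T(\lambda)\|_1\,d\rho\le\|T\|_1$.

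Call a bounded operator $Y$ *tame* if $[A,Y]$ is compact and there is a finite set $\Sigma$ such that $E(\Delta)[A,Y]E(\Delta)$ is trace class for every closed $\Delta$ missing $\Sigma$. The diagonal $[A,Y](\lambda)$ is then defined for almost every $\lambda\notin\Sigma$.

**1.4. Waiting a long time.** The next facts belong to the theory of trace class commutators [2, 12]. We recall the arguments.

**Proposition 2.** *Let $Y$ be tame.*

(a) *$[A,Y](\lambda)=0$ for $\rho_s$-almost every $\lambda\notin\Sigma$.*

(b) *On the absolutely continuous subspace of $A$, the strong limits $Y_\pm=\lim_{t\to\pm\infty}e^{itA}Ye^{-itA}$ exist and commute with $A$. For Lebesgue almost every $\lambda$,*
$$2\pi i\,[A,Y](\lambda)=Y_+(\lambda)-Y_-(\lambda). \tag{4}$$

*Proof.* (a) Compress to the singular part of the range of $E(\Delta)$, and multiply $Y$ by a decomposable operator. It then suffices to show that $\operatorname{tr}[A,Y]=0$ when $A$ is purely singular and $[A,Y]$ is trace class.

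Given vectors $u_1,\dots,u_k$, choose finitely many disjoint intervals $I_j$, of arbitrarily small total length, that carry nearly all of their spectral measures. The projection $P$ onto the span of the vectors $E(I_j)u_i$ nearly fixes each $u_i$, and $\|[A,P]\|_1\le2k\sum|I_j|$. We thus obtain finite rank projections $P\to I$ for which $\operatorname{tr}(P[A,Y])=\operatorname{tr}([P,A]Y)\to0$.

(b) Pearson's theorem [17, Theorem XI.7] says that the limits exist whenever the commutator is trace class. Apply it to $E(\Delta)YE(\Delta)$. If $g$ is continuous and supported in $\Delta$, then $(I-E(\Delta))Yg(A)$ is compact, and compact operators have limit zero. So $Y_\pm$ exist on a dense set of vectors, hence on all.

For trace class $T$, and $u,v$ in the absolutely continuous subspace with bounded fibre norms, Plancherel's theorem gives
$$\int_{\mathbb R}\langle Te^{-itA}u,e^{-itA}v\rangle\,dt=2\pi\int\langle T(\lambda)u(\lambda),v(\lambda)\rangle\,d\lambda .$$
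Take $T=iE(\Delta)[A,Y]E(\Delta)$ to get (4). $\square$

Passage to these limits respects products and order. We will see that $[A,S]$ is trace class. It follows that $S_\pm(\lambda)$ are unitary, and that $(T_h)_\pm=h(S_\pm)$ for continuous $h$.

## 2. Main Theorem

**2.1. The statement.**

**Theorem 3.** *Let $\varphi$ be a nonconstant holomorphic selfmap of $\mathbb U$ with contact function $c$, and let $A=C_\varphi^*C_\varphi$.*

(a) *The essential spectrum of $A$ is $[c_{\inf},c_{\sup}]$, and there is no spectrum below $c_{\inf}$.*

(b) *The spectral measure of $A$ is absolutely continuous on $(-\infty,c_{\sup})$.*

(c) *For almost every $\lambda\in(c_{\inf},c_{\sup})$, the spectral multiplicity of $A$ at $\lambda$ is the number, finite or infinite, of connected components of*
$$F_\lambda=\{\alpha\in\partial\mathbb U:\ c(\alpha)\ge\lambda\}.$$

(d) *If $\varphi$ is not inner, every eigenvalue of $A$ is simple. If $\lambda_1>\lambda_2>\cdots$ are the eigenvalues exceeding $c_{\sup}$, then the inner factor of the $n$th eigenfunction is a Blaschke product of degree exactly $n-1$.*

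**2.2. Discussion.** That $c_{\sup}$ is the square of the essential norm of $C_\varphi$ is due to Cima and Matheson [3]. When $\|\varphi\|_\infty<1$, part (d) is contained in work of Fisher and Micchelli [7] on restriction operators, and we borrow their use of a boundary identity for eigenfunctions. The case $n=1$ is related to Hammond's study of extremal functions [10].

If $\varphi$ is inner, then $A=T_{P_a}$. For $a=0$ this is the identity. For $a\ne0$, the Rosenblum–Ismagilov theorem [13, 18] shows that it has simple absolutely continuous spectrum filling the range of $P_a$. So Theorem 3 holds in this case, and *until §5 we assume that $\varphi$ is not inner.*

The Toeplitz operator $T_c$ in (2) does not see null sets, but the theorem does. For a rational symbol that is not inner, $T_c=0$, and all the continuous spectrum comes from the finitely many points at which $c\neq0$.

**2.3. An adjoint formula.** Let $M_b$ be multiplication by $K_b$, and put
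$$\Pi(z,b)=\frac1{1-b\bar z}-\frac z{z-b}=\frac{b\,(1-|z|^2)}{(b-z)(1-b\bar z)} .$$
As a function of $b$, this is the meromorphic continuation of the Poisson kernel $P_z$. The partial fraction expansion above plays the role of the one in [1].

**Proposition 4.** *For $f,g\in H^2$ and $b\in\mathbb U\setminus\{a\}$,*
$$\langle[M_b^*,A]f,g\rangle=\int_{\mathbb U}\big(f(z)-f(b)\big)\overline{g(z)}\,\Pi(z,b)\,d\nu(z)+f(b)\overline{g(a)}\,\frac{b\bar a}{1-b\bar a}, \tag{5}$$
$$Af(b)=\int_{\mathbb U}\big(f(z)-f(b)\big)\Pi(z,b)\,d\nu(z)+f(b)\Pi(a,b)-\frac{af(a)}{b-a}. \tag{6}$$
*The commutators $[M_b^*,A]$ and $[A,S]$ are trace class.*

*Proof.* We have $M_b^*f(z)=(zf(z)-bf(b))/(z-b)$. By (2), the left side of (5) is the $\mu$-integral of $\overline{g(z)}$ times
$$\frac{f(z)}{1-b\bar z}-M_b^*f(z)=\big(f(z)-f(b)\big)\Pi(z,b)+f(b)\frac{b\bar z}{1-b\bar z}.$$
The first term vanishes on the circle. The second, multiplied by $\bar g$, is conjugate-holomorphic, so it integrates to its value at $a$. This proves (5).

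For $g=1$ the left side of (5) is $Af(b)-M_b^*f(a)$, and (6) follows. The factor $1-|z|^2$ in $\Pi$ makes the right side of (5) a $\nu$-integral of rank one operators of bounded norm, plus one more of rank one. Finally, $M_b^*=(I-bS^*)^{-1}$. $\square$

**2.4. Generalized eigenfunctions.** Let $e_n=z^n$. For $\rho$-almost every $\lambda$, the vectors $e_n(\lambda)$ span a dense subspace of $\mathcal H_\lambda$, and $\sum(n+1)^{-2}\|e_n(\lambda)\|^2<\infty$. So
$$f_x(z)=\sum_n\langle x,e_n(\lambda)\rangle z^n=\langle x,K_z(\lambda)\rangle$$
embeds $\mathcal H_\lambda$ injectively among the holomorphic functions on $\mathbb U$. Since $\int\|K_z\|^2(1-|z|^2)\,d\nu<\infty$, Fubini's theorem shows, for almost every $\lambda$, that
$$\int|f_x|^2(1-|z|^2)\,d\nu<\infty\qquad(x\in\mathcal H_\lambda).$$

Formulas (5) and (6) express $[M_b^*,A]$ and $AK_b$ as absolutely convergent integrals of kernels, so they pass to the fibres. We do this for a countable dense set of $b$ and extend by continuity. The outcome, for almost every $\lambda$ and every $f=f_x$, is as follows.

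* Formula (6) holds with $\lambda f(b)$ on the left.
* The right side of (5), with $g=f$, equals $\Psi_x(b):=\langle[M_b^*,A](\lambda)x,x\rangle$.

By Proposition 2, $\Psi_x\equiv0$ for $\rho_s$-almost every $\lambda$, while for Lebesgue almost every $\lambda$
$$\Psi_x(b)=\frac i{2\pi}\Big\langle\big[(I-bS_+^*)^{-1}-(I-bS_-^*)^{-1}\big]x,x\Big\rangle . \tag{7}$$
Here and below we write $S_\pm$ for $S_\pm(\lambda)$ when working in one fibre.

For area almost every $b$ the integrals may be split. With $\Psi=\Psi_x$, the two formulas become
$$(\lambda-\gamma(b))f(b)=L(b),\qquad \Phi(b)=\Psi(b)+f(b)L^\sharp(b), \tag{8}$$
where
$$\gamma(b)=\Pi(a,b)-\int\Pi\,d\nu,\qquad \Phi(b)=\int|f|^2\,\Pi\,d\nu,$$
$$L(b)=\int f\,\Pi\,d\nu-\frac{af(a)}{b-a},\qquad L^\sharp(b)=\int\bar f\,\Pi\,d\nu-\overline{f(a)}\frac{b\bar a}{1-b\bar a}.$$

## 3. At a boundary point

A rotation carries any given boundary point to $1$, so we work there. The constants implied by $\lesssim$ and $\asymp$ do not depend on $t$, $z$, or $b$.

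**3.1. Local coordinates.** Put $s=|1-z|$ and $d\eta=P_z(1)\,d\nu$. The measure $\eta$ is finite by (1), and $(1-|z|^2)\,d\nu=s^2\,d\eta$. For small $t>0$ let
$$b_t=1-t,\qquad D_t(r)=\{|z-b_t|<rt\},\qquad \varepsilon(t)=\int\frac{ts^3}{(s+t)^4}\,d\eta .$$
Then
$$\varepsilon(t)\to0,\qquad \int_0^1\varepsilon(t)\,\frac{dt}t<\infty,\qquad \eta(D_t(2/3))\lesssim\varepsilon(t).$$
On $D_t(2/3)$ we have $1-|z|\asymp s\asymp t$. If $r$ is $1/8$ or $1/3$ and $b\in D_t(r)$, then
$$|\Pi(z,b)|\lesssim
\begin{cases}
P_z(1)\,s^2/(s+t)^2, & z\notin D_t(2r),\\[2pt]
P_z(1)\,t/|z-b|, & z\in D_t(2r).
\end{cases} \tag{9}$$
We call these the *far* and *near* ranges. Note that $\Pi(z,b)\to P_z(1)$ as $b\to1$.

The Green function $G(z,b)=\log|(1-b\bar z)/(b-z)|$ satisfies $\Pi=-2b\,\partial G/\partial b$. Let $G_t(z)$ be its area mean over $b\in D_t(1/8)$. Put $\theta_t(z)=(z-b_t)/(1-b_tz)$ and $q_t=1-|\theta_t|^2$. Off $D_t(1/8)$ we have $G_t=-\frac12\log(1-q_t)$, and on that disc $G_t\asymp1$. Hence
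$$G_t\asymp q_t\asymp\frac{t(1-|z|^2)}{(s+t)^2},\qquad |2G_t-q_t|\lesssim q_t^2 . \tag{10}$$
Also,
$$\frac{\partial G_t}{\partial t}(z)=\operatorname*{mean}_{b\in D_t(1/8)}\ \operatorname{Re}\frac{(1-b)\,\Pi(z,b)}{tb}. \tag{11}$$
For $f=f_x$ we set
$$V(t)=V_x(t)=\int G_t\,|f|^2\,d\nu .$$

**3.2. Letting $b$ reach the circle.** Formally, putting $b=1$ in (8) gives the identity (12) below. The difficulty is that $f$ need not belong to $L^2(\eta)$.

**Lemma 5.** *Let $\lambda\ne c(1)$, and let $f$ be holomorphic on $\mathbb U$ with $\int|f|^2(1-|z|^2)\,d\nu<\infty$. Suppose that (8) holds, that $\Psi$ has a finite limit $\Psi(1)$ at $1$, and that $V(2^{-j})\to0$. Then $f\in L^2(\eta)$ and*
$$\Psi(1)=\int|f|^2\,d\eta+\frac{|v(f)|^2}{c(1)-\lambda},\qquad\text{where}\quad v(f)=\int f\,d\eta-\frac{af(a)}{1-a}. \tag{12}$$

*Proof.* Constants may depend on $f$ and $\lambda$. Put $d\kappa=|f|^2d\eta$ and
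$$J(t)=\int\frac{s^2}{(s+t)^2}\,d\kappa,\qquad W(t)=\int\frac{s^2}{(s+t)^2}\,|f|\,d\eta .$$
By (10), $V(t)\asymp tJ(t)$. Since $J$ is decreasing, the hypothesis gives $tJ(t)\to0$, and so $V(t)\to0$.

*Step 1: a differential inequality.* We claim that
$$|V'(t)|\lesssim1+W(t)^2+\varepsilon(t)J(t). \tag{13}$$
Let $r$ be $1/8$ or $1/3$. For $b\in D_t(r)$ put
$$I_\kappa(b)=\int_{D_t(2r)}\frac{t\,d\kappa(z)}{|z-b|},$$
and define $I_\eta(b)$ in the same way. By (9) and dominated convergence,
$$\gamma(b)=c(1)+o(1)+O(I_\eta).$$
By (9) and the Cauchy–Schwarz inequality,
$$|L|+|L^\sharp|\lesssim1+W+(I_\kappa I_\eta)^{1/2},\qquad |\Phi|\lesssim J+I_\kappa .$$
Where $I_\eta$ is below a suitable small constant, $\lambda-\gamma(b)$ is bounded away from zero, and (8) gives $|\Phi|\lesssim1+W^2+I_\kappa I_\eta$. Elsewhere we use $|\Phi|\lesssim J+I_\kappa$. In both cases
$$|\Phi|\lesssim1+W^2+JI_\eta+I_\kappa I_\eta^{1/2}.$$
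By Minkowski's inequality, the $L^{3/2}$ means of $I_\kappa$ and $I_\eta$ over $D_t(r)$ are at most constant multiples of $\kappa(D_t(2r))$ and $\varepsilon(t)$. Hölder's inequality now gives
$$\operatorname*{mean}_{D_t(r)}|\Phi|\lesssim1+W^2+\varepsilon J+\varepsilon^{1/2}\kappa(D_t(2r)). \tag{14}$$

As distributions, $\bar\partial(\Phi/b)=\pi|f|^2\nu$. Test this against a bump function that equals $1$ on $D_t(1/4)$ and is supported in $D_t(1/3)$. Using (14) with $r=1/3$, and $\kappa(D_t(2/3))\lesssim J$, we get
$$\kappa(D_t(1/4))\lesssim\operatorname*{mean}_{D_t(1/3)}|\Phi|\lesssim1+W^2+\varepsilon^{1/2}J .$$
Insert this into (14) with $r=1/8$. In view of (11), the result is (13).

*Step 2: $\kappa$ is finite.* Suppose not, so that $J(t)\to\infty$. Since $tJ(t)\to0$, there is a sequence of values $t\to0$ such that
$$\tau J(\tau)\le tJ(t)\qquad(0<\tau\le t).$$
For these $t$, integration of (13) gives
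$$tJ(t)\lesssim t+\int_0^tW(\tau)^2\,d\tau+tJ(t)\int_0^t\varepsilon(\tau)\,\frac{d\tau}\tau .$$
The first and last terms on the right are $o(tJ(t))$. We obtain a contradiction by showing that the middle one is too.

Write $W=W_1+W_2$, splitting its integral into the parts $s>t$ and $s\le t$. We have $\kappa\{s>t\}\le4J(t)$. So for each fixed $\delta>0$,
$$W_1(\tau)\le C_\delta+2\,\eta\{s\le\delta\}^{1/2}J(t)^{1/2}.$$
Thus $W_1=o(J(t)^{1/2})$, uniformly in $\tau$.

For $j\ge0$ let $\eta_j$ be the $\eta$-measure of $\{2^{-j-1}t<s\le2^{-j}t\}$. The $\kappa$-measure of this set is at most $4J(2^{-j-1}t)\le2^{j+3}J(t)$. Hence
$$W_2(\tau)\lesssim J(t)^{1/2}\sum_{j\ge0}\frac{2^{j/2}\eta_j^{1/2}}{(1+2^j\tau/t)^2}.$$
Squaring and integrating,
$$\int_0^tW_2^2\,d\tau\lesssim tJ(t)\sum_{j,l}2^{-|j-l|/2}(\eta_j\eta_l)^{1/2}\lesssim tJ(t)\,\eta\{s\le t\}=o(tJ(t)).$$

*Step 3: the limit.* Since $\kappa$ and $\eta$ are finite, the means of $I_\kappa$ and $I_\eta$ over $D_t(1/8)$ tend to zero. Choose points $b\to1$ in these discs at which (8) holds and $I_\kappa+I_\eta\to0$. The near parts of all the integrals then vanish in the limit, and the far parts converge by (9). So
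$$\gamma(b)\to c(1),\qquad L(b)\to v(f),\qquad L^\sharp(b)\to\overline{v(f)},\qquad \Phi(b)\to\kappa(\mathbb U).$$
Now (8) gives (12). $\square$

A nonzero holomorphic function has only countably many zeros, and $\nu$ is nonzero and has no atoms. We therefore have the following consequence.

**Corollary 6.** *If $\lambda<c(1)$, $x\neq0$, and $\Psi_x\equiv0$, then $V_x(2^{-j})$ does not tend to zero.*

**3.3. Cutting the circle.** To find the limit of $V$ we use the sawtooth function
$$\chi(e^{i\vartheta})=\frac{\pi-\vartheta}2\quad(0<\vartheta<2\pi),\qquad \chi(1)=0 .$$
It is the bounded pointwise limit, as $r\to1$, of $\chi_r=\sum_{n\ge1}r^n\sin(n\vartheta)/n$. Put $X=T_\chi$ and $X_r=T_{\chi_r}$.

**Lemma 7.** *The operator $X$ is tame, with $\Sigma=\{c(1)\}$. For $\rho_s$-almost every $\lambda\ne c(1)$ we have $V_x(2^{-j})\to0$ for all $x\in\mathcal H_\lambda$.*

*For Lebesgue almost every $\lambda$, the following hold for the self-adjoint operators $Z_\pm=X_\pm(\lambda)-\chi(S_\pm)$.*

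(a) *$V_x(2^{-j})\to\frac1{2\pi}\langle(Z_+-Z_-)x,x\rangle$ for all $x\in\mathcal H_\lambda$.*

(b) *$Z_\pm$ vanishes on the orthogonal complement of $\ker(S_\pm-I)$, and $Z_\pm^2=\pi^2/4$ on that kernel.*

(c) *$\operatorname{tr}\big(X_+(\lambda)-X_-(\lambda)\big)=\pi\big(\mathbf 1_{\{\lambda<c(1)\}}-m\{c>\lambda\}\big)$.*

*Proof.* Here "near" and "far" refer to $D_t(1/4)$. Let $E=E(\{|\lambda-c(1)|\ge\delta\})$, where $\delta>0$ is arbitrary.

*Step 1: kernels are approximate eigenvectors.* By (9),
$$\int_{\rm far}|\Pi(z,b_t)|^2\,d\nu\lesssim\frac{\varepsilon(t)}t .$$
So the functionals $f\mapsto\int_{\rm far}f\,\Pi\,d\nu$ and $f\mapsto\int_{\rm far}f\,\overline\Pi\,d\nu$ have squared norms $\lesssim\varepsilon(t)/t$.

In the near range, $|(f(z)-f(b_t))\Pi(z,b_t)|\lesssim t^{-3/2}\|f\|$, and this range has $\nu$-measure $\lesssim t\varepsilon(t)$. Put $\gamma_t=\Pi(a,b_t)-\int_{\rm far}\Pi\,d\nu$, so that $\gamma_t\to c(1)$. Formula (6) gives
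$$\|(A-\overline{\gamma_t})K_{b_t}\|^2\lesssim1+\varepsilon(t)/t .$$
Consequently
$$(A-c(1))k_{b_t}\to0\qquad\text{and}\qquad\int_0^1\|EK_r\|^2\,dr<\infty. \tag{15}$$

*Step 2: the commutator.* Let $T(t)=T_{G_t\nu}$, a trace class operator. For far $z$, the mean value property reduces (11) to $\operatorname{Re}\Pi(z,b_t)/b_t$. For near $z$, its right side is $O(1/t)$. Compare this with (5), split in the same way. We find, in the weak sense,
$$T'(t)=\frac1{b_t}\operatorname{Re}[M_{b_t}^*,A]+\operatorname{Re}(y_t\otimes K_{b_t})+N_t ,$$
where
$$\|y_t\|^2\lesssim1+\varepsilon(t)/t,\qquad \|N_t\|_1\lesssim\varepsilon(t)/t .$$
Here $N_t$ collects the two near parts, and $y_t$ comes from the coefficient of $f(b_t)$ in the rest of (5).

Since $M_r^*=\sum r^nS^{*n}$, we also have
$$\frac d{dr}\,i[A,X_r]=\frac1r\operatorname{Re}[M_r^*,A].$$
As $t\to0$, $T(t)\to0$ weakly and $X_{1-t}\to X$ strongly. Therefore
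$$T(t)-i[A,X-X_{1-t}]=\int_0^t\big(\operatorname{Re}(y_\tau\otimes K_{b_\tau})+N_\tau\big)\,d\tau . \tag{16}$$

Restriction to $[0,1]$ is bounded from $H^2$ to $L^2(0,1)$, by the Fejér–Riesz inequality. Since $\int\|y_\tau\|^2d\tau<\infty$, the right side of (16) is Hilbert–Schmidt. By (15), its compression by $E$ converges absolutely in trace norm. Thus $X$ is tame.

This absolute convergence also shows that the diagonal of (16) tends to zero along $t=2^{-j}$, for $\rho$-almost every $\lambda\ne c(1)$. Since $\langle T(t)(\lambda)x,x\rangle=V_x(t)$, Proposition 2 gives both (a) and the assertion about $\rho_s$.

*Step 3: proof of (b).* We have $X(I-S)=T_{\chi(1-z)}$, and this symbol is continuous. Hence $Z_\pm(I-S_\pm)=0$, which is the first assertion.

Next, $T_{\chi^2}-X^2=H^*H$, where $H$ is the Hankel operator with symbol $\chi$. From the Fourier series of $\chi$ and the Fejér–Riesz inequality,
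$$\|Hf\|^2=\frac14\sum_{j\ge0}\Big|\int_0^1f(r)r^j\,dr\Big|^2\lesssim\int_0^1|f(r)|^2\,dr .$$
By (15), $HE$ is Hilbert–Schmidt, so $(H^*H)_\pm=0$. The function $\chi^2$ becomes continuous when given the value $\pi^2/4$ at $1$. This proves the second assertion.

*Step 4: proof of (c).* Let $p$ be a real polynomial and $B=p(A)$. Computed in the monomial basis, $\operatorname{tr}[B,S^n]$ telescopes, and by (3) it equals $n\int p(c)\zeta^n\,dm(\zeta)$. Since $\partial\chi_r/\partial\vartheta=(P_r-1)/2$, we obtain
$$\operatorname{tr}\big(p'(A)\,i[A,X_r]\big)=i\operatorname{tr}[B,X_r]=\frac12\int p(c)(P_r-1)\,dm . \tag{17}$$

Now write $b=b_t$ and $k=k_b$. Let $U$ be multiplication by $\theta_t$, and put $\Gamma=A-U^*AU=T_{q_t\nu}$. Then $\operatorname{tr}\Gamma=\int|k|^2d\nu\le\|A\|$, and
$$\|T_{q_t^2\nu}\|_1\lesssim\int\frac{t^2s^2}{(s+t)^4}\,d\eta\to0 .$$
Thus $\|2T(t)-\Gamma\|_1\to0$ by (10), and $\|\Gamma\|\to0$ by the Cauchy–Schwarz inequality.

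Since $I-UU^*=k\otimes k$ and $U^*k=0$,
$$[A,U]=-U\Gamma+k\otimes U^*(A-c(1))k .$$
So $[A,U]$ is bounded in trace norm and, by (15), tends to zero in operator norm. Expand $U^*[B,U]$ as a sum of terms containing one factor $[A,U]$, and move $U^*$ next to that factor. The errors tend to zero in trace norm, so
$$\operatorname{tr}(p'(A)\Gamma)=\operatorname{tr}(B-U^*BU)+o(1).$$
The last trace telescopes in the orthonormal basis $(\theta_t^nk)_{n\ge0}$. By (3) and (15), it equals
$$\langle Bk,k\rangle-\int p(c)P_b\,dm=p(c(1))-\int p(c)P_b\,dm+o(1).$$
Combining this with (17) gives
$$\operatorname{tr}\Big(p'(A)\big(T(t)+i[A,X_{1-t}]\big)\Big)\to\frac12\Big(p(c(1))-\int p(c)\,dm\Big).$$

The measures $\operatorname{tr}\big(E(d\lambda)(T(t)+i[A,X_{1-t}])\big)$ have bounded total variation, by (17) and the bound on $\operatorname{tr}\Gamma$. They therefore converge weakly to
$$\tfrac12\big(\mathbf 1_{\{\lambda<c(1)\}}-m\{c>\lambda\}\big)\,d\lambda .$$
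By (16), they converge in total variation on $\{|\lambda-c(1)|\ge\delta\}$ to $\operatorname{tr}\big(i[A,X](\lambda)\big)\,d\rho$. Now (4) gives (c). $\square$

## 4. Proof of the Main Theorem

**4.1. No singular spectrum.** Rotate so that $c(1)=c_{\sup}$, which is possible by upper semicontinuity. For $\rho_s$-almost every $\lambda<c_{\sup}$, each $x\in\mathcal H_\lambda$ has $\Psi_x\equiv0$ by §2.4, and $V_x(2^{-j})\to0$ by Lemma 7. Corollary 6 forces $\mathcal H_\lambda=\{0\}$. This proves (b).

**4.2. Good levels.** A *rational arc* will be a closed arc whose endpoints have rational arguments. Fix a countable dense set $\mathcal C\subset\partial\mathbb U$ that contains a maximum point of $c$ on each rational arc.

We consider only those $\lambda\in(c_{\inf},c_{\sup})$ that are neither values of $c$ on $\mathcal C$ nor infima of $c$ over rational arcs. We also discard the null sets that arise when §3 is applied at the points of $\mathcal C$. Then $c>\lambda$ on the interior of $F_\lambda$, and every rational arc meeting $F_\lambda$ contains a point of $\mathcal C$ at which $c>\lambda$.

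For almost every such $\lambda$,
$$\text{the spectra of }S_+(\lambda)\text{ and }S_-(\lambda)\text{ lie in the boundary of }F_\lambda . \tag{18}$$
Indeed, Proposition 1 gives $\lambda\le c_n(S_\pm)$ for every $n$, so these spectra lie in $F_\lambda$. It also gives $u(S_\pm)\le\lambda$ for each continuous $u\le c$. An interior point $\beta$ of $F_\lambda$ is interior to a rational arc on which $\inf c>\lambda$. So $u(\beta)>\lambda$ for some member $u$ of a fixed countable family of such functions, and $\beta$ lies in neither spectrum.

**4.3. Counting from below.** Suppose $F_\lambda$ has at least $n$ components. Then there are points $\alpha_1,\beta_1,\dots,\alpha_n,\beta_n$ of $\mathcal C$, in counterclockwise order, with $c(\alpha_j)>\lambda>c(\beta_j)$.

Let $Q$ be the Toeplitz operator whose symbol is the indicator of the union of the arcs from $\alpha_j$ to $\beta_j$. If $X_\alpha$ denotes the sawtooth operator with its jump at $\alpha$, then $Q$ differs by a scalar from $\pi^{-1}\sum_j(X_{\alpha_j}-X_{\beta_j})$. By Lemma 7(c),
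$$\operatorname{tr}\big(Q_+(\lambda)-Q_-(\lambda)\big)=n .$$
Since $0\le Q_\pm(\lambda)\le I$, we get $\dim\mathcal H_\lambda\ge n$.

In particular $\mathcal H_\lambda\ne\{0\}$ for almost every $\lambda\in(c_{\inf},c_{\sup})$. With Proposition 1 this proves (a). If $c$ is constant, Proposition 1 alone suffices.

**4.4. Counting from above.** Suppose $F_\lambda$ has exactly $n<\infty$ components. Its boundary is then finite. For a boundary point $\omega$, let $P_\pm^\omega$ be the projection onto $\ker(S_\pm-\omega)$. By (18), $\mathcal H_\lambda$ is the orthogonal sum of the ranges of the $P_+^\omega$.

*Case 1: $F_\lambda$ is not a single point.* We first show that the ranges of $P_+^\omega$ and $P_-^\omega$ meet only in $0$. If $x$ lies in both, then $\Psi_x\equiv0$ by (7). Choose $\beta\in\mathcal C$ with $\beta\ne\omega$ and $c(\beta)>\lambda$. Lemma 7(a),(b), applied at $\beta$, gives $V_x(2^{-j})\to0$. So $x=0$ by Corollary 6. It follows that
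$$\langle(P_-^\omega-P_+^\omega)x,x\rangle<0\qquad\text{for every nonzero }x\in\operatorname{ran}P_+^\omega . \tag{19}$$

Now let $\beta=\omega e^{i\vartheta}\in\mathcal C$, with $\vartheta>0$ small. This point lies outside the spectra of $S_\pm$. So $\Psi_x$ is continuous there, and Lemma 7 at $\beta$ gives $V_x(2^{-j})\to0$ for every $x$. Hence Lemma 5 applies at $\beta$. It shows that the quadratic form $x\mapsto\Psi_x(\beta)$ is

* nonnegative, if $c(\beta)>\lambda$;
* nonnegative on the kernel of a linear functional, if $c(\beta)<\lambda$.

On the other hand, (7) gives
$$\vartheta\,\Psi_x(\omega e^{i\vartheta})\to\frac1{2\pi}\langle(P_-^\omega-P_+^\omega)x,x\rangle\qquad(\vartheta\downarrow0),$$
uniformly on the unit sphere of $\mathcal H_\lambda$.

Compare this with (19). If the points just counterclockwise of $\omega$ belong to $F_\lambda$, then $P_+^\omega=0$. Otherwise $P_+^\omega$ has rank at most one. The second alternative occurs for exactly $n$ points $\omega$, so $\dim\mathcal H_\lambda\le n$.

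*Case 2: $F_\lambda$ is a single point.* This point belongs to $\mathcal C$, and we rotate it to $1$. Then $S_\pm=I$, so $\Psi_x\equiv0$ for all $x$. By Corollary 6 and Lemma 7(a),
$$\langle(Z_+-Z_-)x,x\rangle>0\qquad(x\ne0).$$
Since $Z_\pm^2=\pi^2/4$, this is possible only if $Z_+=\frac\pi2I$ and $Z_-=-\frac\pi2I$. Here $Z_\pm=X_\pm(\lambda)$, so Lemma 7(c) reads $\pi\dim\mathcal H_\lambda=\pi$.

This completes the proof of (c).

**4.5. Eigenfunctions and their zeros.** Let $f$ and $g$ be eigenfunctions of $A$ with the same eigenvalue $\lambda$. Test the eigenvalue equations against $z^ng$ and $z^nf$. This identifies all the Fourier coefficients in the identity
$$(\lambda-c(\zeta))\,f(\zeta)\overline{g(\zeta)}=\int_{\mathbb U}f\bar g\,P_z(\zeta)\,d\nu(z)\qquad\text{for almost every }\zeta\in\partial\mathbb U. \tag{20}$$
On a two-dimensional space of eigenfunctions, for almost every $\zeta$, the left side would be a form of rank at most one and the right side a positive definite form. So $\lambda$ is simple.

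Let $\Theta$ be the inner factor of $f$, and let $d=\dim\operatorname{ran}E((\lambda,\infty))$. We show that $d=\dim(H^2\ominus\Theta H^2)$, which gives (d).

For a polynomial $h$, dominate $|h|^2$ in $\mathbb U$ by its Poisson integral and use (20) with $g=f$. The result is
$$\langle A(hf),hf\rangle\le\lambda\|hf\|^2 . \tag{21}$$
By Beurling's theorem, the form $[g,g]=\langle(A-\lambda)g,g\rangle$ is nonpositive on $\Theta H^2$. Thus $d\le\dim(H^2\ominus\Theta H^2)$.

For the reverse inequality, note that adding a multiple of $f$ to $g$ does not change $[g,g]$. Also, for every nonconstant inner $\theta$ and every $g\ne0$,
$$[g,g]-[\theta g,\theta g]=\int(1-|\theta|^2)|g|^2\,d\nu>0 .$$
Suppose $\mathcal N$ is a finite-dimensional subspace with $f\notin\mathcal N$ and $\theta\mathcal N\subset\mathcal N+\mathbb Cf$. Suppose also that the operator $T$ induced on $\mathcal N$ by multiplication by $\theta$ has spectral radius less than $1$. Then for nonzero $g\in\mathcal N$,
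$$[g,g]>[Tg,Tg]\ge[T^2g,T^2g]\ge\cdots\to0 .$$
So the form is positive definite on $\mathcal N$, and $d\ge\dim\mathcal N$. There are two cases to which we apply this.

* If $q$ is a polynomial of degree $k$ whose zeros are zeros of $f$ in $\mathbb U$, counting multiplicity, take $\theta=z$ and $\mathcal N=\{fp/q:\deg p<k\}$. The eigenvalues of $T$ are the zeros of $q$, so $d\ge k$.
* If $f$ has a nonconstant singular inner factor, let $\theta$ be a $k$th root of it and let $\mathcal N$ be the span of $f/\theta,\dots,f/\theta^k$. Then $T$ is nilpotent, so $d\ge k$ for every $k$.

This proves the reverse inequality, and with it Theorem 3. $\square$

## 5. Norms and rational symbols

From here on $\varphi$ may be inner.

**5.1. Schmidt expansions.** Theorem 3 tells us which composition operators have a singular value decomposition in the discrete sense.

**Corollary 8.** *The following are equivalent.*

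(i) *$C_\varphi^*C_\varphi$ has an orthonormal basis of eigenvectors.*

(ii) *The contact function is constant.*

(iii) *$C_\varphi^*C_\varphi$ is a compact perturbation of a scalar.*

*Proof.* If $c$ is not constant, there is absolutely continuous spectrum by Theorem 3(c). If $c$ is constant, the essential spectrum is a single point by Theorem 3(a). Finally, (iii) implies (i) by the spectral theorem. $\square$

**5.2. Recognizing the norm.** By §4.5, when $\varphi$ is not inner, an eigenvalue of $A$ equals $\|C_\varphi\|^2$ exactly when its eigenfunction is outer. The same argument gives a sharp Schur test, valid whether or not the norm is attained.

**Corollary 9.** *For every nonconstant $\varphi$,*
$$\|C_\varphi\|^2=\inf_{f\in H^2\ \mathrm{outer}}\ \operatorname*{ess\,sup}_{\zeta\in\partial\mathbb U}\Big(c(\zeta)+\frac1{|f(\zeta)|^2}\int_{\mathbb U}|f|^2P_z(\zeta)\,d\nu(z)\Big).$$

*Proof.* If the essential supremum is $\lambda$ for some outer $f$, then (21) holds as before. Hence $A\le\lambda$.

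Conversely, let $\lambda>\|A\|$ and $f=(\lambda-A)^{-1}1$. Testing $(\lambda-A)f=1$ against $z^nf$ gives
$$(\lambda-c)|f|^2-\int|f|^2P_z\,d\nu=f(0)>0\quad\text{almost everywhere on }\partial\mathbb U.$$
So the essential supremum for $f$ is at most $\lambda$. Up to scalars, $f$ is the only maximizer of $|g(0)|^2/\langle(\lambda-A)g,g\rangle$. Its outer factor gives a ratio at least as large, so $f$ is outer. $\square$

**5.3. Back to rational maps.** Let $\varphi$ be rational and not a finite Blaschke product. Then $\varphi$ takes only finitely many points of the circle to the circle. The singular parts of its Aleksandrov–Clark measures consist of masses $1/|\varphi'(\zeta)|$ at these points, so
$$c(\alpha)=\sum_{|\zeta|=1,\ \varphi(\zeta)=\alpha}\frac1{|\varphi'(\zeta)|}.$$

**Corollary 10.** *For such $\varphi$, the operator $C_\varphi^*C_\varphi$ is unitarily equivalent to*
$$D\ \oplus\bigoplus_{c(\alpha)>0}\big(\text{multiplication by }\lambda\text{ on }L^2(0,c(\alpha))\big),$$
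*where $D$ is a diagonal operator, possibly absent, with distinct entries none of which is less than $\max c$. In particular, the nonzero values of $c$, listed with repetitions, are unitary invariants of $C_\varphi$.*

The formula of [11] turns $Af=\lambda f$ into an explicit functional equation for the entries of $D$. For those exceeding $\max c$, Theorem 3(d) says that counting the zeros of a solution reveals the position of its eigenvalue in the list.

**Example 11.** The map $\varphi(z)=1/(3-z-z^2)$, studied in [1], touches the circle only at $\varphi(1)=1$, where $\varphi'(1)=3$. So $A$ has simple absolutely continuous spectrum on $[0,1/3]$ and no other spectrum below $1/3$. Since $\|A\|\ge1$, it also has a largest eigenvalue, which is simple and has an outer eigenfunction.

**Example 12.** The maps $z/(2-z^n)$ and $(1+z^n)/2$ both touch the circle exactly at the $n$th roots of unity. The first fixes these points, with derivative $n+1$, so $A$ has absolutely continuous spectrum $[0,1/(n+1)]$ of multiplicity $n$. The second sends them all to $1$, so $c(1)=2$ and $A$ has absolutely continuous spectrum $[0,2]$ of multiplicity one.

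Two questions are left open by Theorem 3. It does not say how many eigenvalues lie above $c_{\sup}$, and it does not decide whether $c_{\sup}$ itself can be an eigenvalue when $\varphi$ is not inner.

## References

1. P. S. Bourdon and J. H. Shapiro, Adjoints of rationally induced composition operators, *J. Funct. Anal.* 255 (2008), 1995–2012.
2. R. W. Carey and J. D. Pincus, Commutators, symbols and determining functions, *J. Funct. Anal.* 19 (1975), 50–80.
3. J. A. Cima and A. L. Matheson, Essential norms of composition operators and Aleksandrov measures, *Pacific J. Math.* 179 (1997), 59–64.
4. J. H. Clifford and M. G. Dabkowski, Singular values and Schmidt pairs of composition operators on the Hardy space, *J. Math. Anal. Appl.* 305 (2005), 183–196.
5. C. C. Cowen, Linear fractional composition operators on $H^2$, *Integral Equations Operator Theory* 11 (1988), 151–160.
6. C. C. Cowen and E. A. Gallardo-Gutiérrez, A new class of operators and a description of adjoints of composition operators, *J. Funct. Anal.* 238 (2006), 447–462.
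7. S. D. Fisher and C. A. Micchelli, Optimal sampling of holomorphic functions II, *Math. Ann.* 273 (1985), 131–147.
8. E. A. Gallardo-Gutiérrez, M. Lindström, and P. Mleczko, Spectra of composition operators on Hardy spaces: towards a complete description, arXiv:2612.36771. See also [9].
9. R.-Y. Chen and Y.-X. Gao, The spectrum and essential spectrum of composition operators on $H^2(\mathbb D)$, arXiv:2612.33024.
10. C. Hammond, On the norm of a composition operator with linear fractional symbol, *Acta Sci. Math. (Szeged)* 69 (2003), 813–829.
11. C. Hammond, J. Moorhouse, and M. E. Robbins, Adjoints of composition operators with rational symbol, *J. Math. Anal. Appl.* 341 (2008), 626–639.
12. J. W. Helton and R. E. Howe, Integral operators: commutators, traces, index and homology, Lecture Notes in Math. 345, Springer, 1973, 141–209.
13. R. S. Ismagilov, On the spectrum of Toeplitz matrices, *Dokl. Akad. Nauk SSSR* 149 (1963), 769–772.
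14. T. L. Kriete, B. D. MacCluer, and J. L. Moorhouse, Toeplitz-composition $C^*$-algebras, *J. Operator Theory* 58 (2007), 135–156.
15. D. Li, H. Queffélec, and L. Rodríguez-Piazza, A spectral radius type formula for approximation numbers of composition operators, arXiv:1407.2171.
16. H. Queffélec and K. Seip, Decay rates for approximation numbers of composition operators, arXiv:1302.4116.
17. M. Reed and B. Simon, *Methods of Modern Mathematical Physics III: Scattering Theory*, Academic Press, 1979.
18. M. Rosenblum, A concrete spectral theory for self-adjoint Toeplitz operators, *Amer. J. Math.* 87 (1965), 709–718.
19. J. H. Shapiro, The essential norm of a composition operator, *Ann. of Math.* 125 (1987), 375–404.
20. A. V. Sobolev and D. Yafaev, On spectral analysis of self-adjoint Toeplitz operators, arXiv:1906.07075.
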